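\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Maximal Spectral Gaps for Kleinian Groups of Dimension Near Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct convex cocompact Kleinian groups, with limit sets of dimension arbitrarily close to $2$, whose only square-integrable Laplace eigenfunction is the Patterson-Sullivan one. Their spectral gaps are therefore maximal, and tend to the largest possible value, $1$. The groups are random thin subgroups of a single arithmetic reflection group.
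\end{abstract}

\maketitle

\section{Introduction}

In 1985, Phillips and Sarnak \cite{PS} showed that an infinite volume Hecke group has no discrete spectrum other than its base eigenvalue; one says that its spectral gap is \emph{maximal} (see \S\ref{sec:prelim} for background). The dimensions of these groups fill the interval $(1/2,1)$, so a Fuchsian group can be arbitrarily close to a lattice and still have a maximal gap. In $\HH^3$, Kelmer, Kontorovich and Lutsko \cite{KKL} settled a question of Sarnak by proving that the Apollonian group, of dimension $1.30\dots$, has a maximal gap. We show that in $\HH^3$, too, maximal gaps persist to the top of the range of dimensions.

\begin{theorem}[Maximal Gaps Near Dimension Two]\label{thm:main}
For every $\epsilon>0$ there is a torsion-free convex cocompact group $\Gamma<\operatorname{PSL}_2(\mathbb C)$, with limit set of dimension $\delta\in(2-\epsilon,2)$, such that the spectrum of the Laplacian on $L^2(\Gamma\backslash\HH^3)$ is exactly
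$$\{\delta(2-\delta)\}\cup[1,\infty).$$
The dimensions of such groups are dense in some interval $[\delta_*,2]$ with $\delta_*<2$, and the groups can all be taken inside one arithmetic lattice.
\end{theorem}

For these groups, orbits can be counted with an error close to the square root of the main term.

\begin{corollary}\label{cor:count}
The supremum of the spectral gap $\lambda_1-\lambda_0$ over geometrically finite hyperbolic $3$-manifolds of infinite volume is $1$. For $\Gamma$ as above, $o\in\HH^3$ and $f\in C_c^\infty(\R)$, we have
$$\sum_{\gamma\in\Gamma}f(\dist(o,\gamma o)-R)=c\,e^{\delta R}\int_\R f(t)e^{\delta t}\,dt+O(Re^{R})$$
as $R\to\infty$, where $c=c(\Gamma,o)>0$.
\end{corollary}

As $\delta\to2$, the volume of the thickened convex core must tend to infinity \cite{BC}, so Theorem \ref{thm:main} asks for large expanders that meet the Ramanujan bound exactly. The method of \cite{KKL} would need lattices of large covolume with $\lambda_1\ge1$, whereas the known bound for congruence lattices is $975/1024$ \cite{BB}. Random covers give nearly optimal gaps for surfaces \cite{HM,MN}. In dimension three, the closest works are those of Hide, Petri, Roig-Sanchis and Thomas \cite{HPRT}, on random covers of the Apollonian orbifold and lattices built from them, and of Magee and Thomas \cite{MT}, on flat unitary bundles. Passing to a finite cover does not change $\delta$, so a different construction is needed here.

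To a prime $p\equiv\pm1 \pmod 5$ and a parameter $z\in(0,1)$, we attach in \S\ref{sec:model} a random, possibly disconnected, hyperbolic manifold $M_{p,z}$. It is assembled from $p^4$ right-angled dodecahedra, with a proportion $1-z$ of the walls left unglued. Theorem \ref{thm:main} follows from the next statement, by taking the component that carries the eigenvalue.

\begin{theorem}\label{thm:random}
There are $z_0<1$ and a continuous function $\delta:(z_0,1)\to(1,2)$, with $\delta(z)\to2$ as $z\to1$, such that the following holds for each $z\in(z_0,1)$. With probability tending to $1$ as $p\to\infty$, the orientation double cover of $M_{p,z}$ has exactly one eigenvalue below $1$, counted with multiplicity, and this eigenvalue is $\delta(z)(2-\delta(z))+o(1)$.
\end{theorem}

There are two main ideas. The first is to reduce the linear reflection representation modulo $p$, and to replace each sign change $a\mapsto-a$ by a random involution of $\F_p$. Orthogonality of the roots keeps all the relations of the group intact. The second is that unglued walls damp long paths exponentially, which pushes both the random fluctuations and the contribution of surface subgroups strictly below the critical line. This is why no $\epsilon$ is lost in the spectrum. The constant $\delta_*$ comes from a compactness argument and is not explicit, and we do not claim that our limit sets are circle packings.

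The nonlinear action is in the spirit of Caprace and Kassabov \cite{CK}. Our trace estimate uses Bordenave's centering \cite{Bo}, at the length scale $(\log\log p)^2$ used by Mohanty, O'Donnell and Paredes \cite{MOP}. Transfer operators were applied to random covers by Magee and Naud \cite{MN}. The deterministic ingredients are collected in \S\ref{sec:prelim}, and the theorems are proved in \S\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $C$ denotes a positive absolute constant and $C_m$ a constant depending only on $m$. Both may change from line to line.

\subsection{The Dodecahedral Group}\label{sec:W}
Let $P\subset\HH^3\subset\R^{3,1}$ be the regular right-angled dodecahedron, with center $o$, set of faces $V$, and outward unit normals $b_v$. For $u\ne v$, the product $\ip{b_u}{b_v}$ is $0$ if the faces are adjacent, and is $-\varphi$ or $-\varphi^2$ otherwise, where $\varphi$ is the golden ratio. The reflections $r_vy=y-2\ip y{b_v}b_v$ generate a cocompact arithmetic lattice $W$, which preserves the rank four module $\mathcal L=\sum\Z[\varphi]b_v$. The Galois conjugate of the form on $\mathcal L$ is definite, so every subspace spanned by some of the $b_v$ is nondegenerate.

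We recall some standard facts; see \cite{Da}. A \emph{wall} of \emph{type} $v$ is a $W$-translate of the plane $b_v^\perp$. Two walls either meet orthogonally or are at distance at least $1/C$, and walls of the same type are disjoint. \emph{Beyond} a wall means on the side away from $o$, and $D_v\subset S^2=\partial\HH^3$ is the open disc beyond $b_v^\perp$. A word $v_1\cdots v_l$ for $g\in W$ describes a gallery of tiles from $P$ to $gP$, whose $i$-th step crosses the wall with normal
$$\beta_i=r_{v_1}\cdots r_{v_{i-1}}b_{v_i}.$$
The word is reduced, so that $l=|g|$, if and only if no wall is crossed twice. Any word can be brought to any reduced word for the same element by commuting the letters of adjacent faces and cancelling squares. Reduced galleries are uniform quasi-geodesics, and two with the same ends stay within distance $C$ of each other at equal times.

In a reduced word, step $i<j$ is a \emph{predecessor} of step $j$ if the two walls are disjoint. For $i<j$,
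\begin{equation}\label{eq:pos}
\ip{\beta_i}{\beta_j}>1\ \text{ if $i$ is a predecessor of $j$},\qquad \ip{\beta_i}{\beta_j}=0\ \text{ otherwise.}
\end{equation}
The relation is transitive. Hence commutations can move the predecessors of $j$, followed by $j$, to the front of the word. We call the product $h$ of the predecessors the \emph{stem} of step $j$. The $j$-th wall contains a face of $hP$.

\subsection{Spectral Theory}
Let $\Delta\ge0$ be the Laplacian, and let $\Gamma$ be a geometrically finite group of isometries of $\HH^3$, of infinite covolume, with limit set of dimension $\delta$. By \cite{LP}, the spectrum on $L^2(\Gamma\backslash\HH^3)$ consists of the purely continuous part $[1,\infty)$ and finitely many eigenvalues below $1$. We write these as $s(2-s)$ with $s>1$. They exist only if $\delta>1$, and then the smallest, $\lambda_0=\delta(2-\delta)$, is simple, with a positive eigenfunction \cite{Su}. Let $\lambda_1$ be the next point of the spectrum. The gap is \emph{maximal} if $\lambda_1=1$.

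We need one fact about the lattice $W$. From now on, $\omega$ denotes either of the characters $1$ and $\det$ of $W$.

\begin{lemma}\label{lem:P}
If $\Delta F=\lambda F$ on $\HH^3$ with $\lambda\le1$, and $F\circ g=\omega(g)F$ for all $g\in W$, then $F$ is constant.
\end{lemma}

\begin{proof}
If $\omega=\det$, then $F$ vanishes on $\partial P$. Dirichlet eigenvalues of bounded domains exceed $1$, so $F=0$. Now let $\omega=1$, so that $F$ satisfies the Neumann condition on $P$. The circumradius $R$ of $P$ satisfies $\sinh^2R=3\varphi/2$.

Let $t$ be the signed distance to a mirror of symmetry of $P$. On $P$ we have $\sinh^2t\le\varphi^3/2$, whence $t\tanh t<0.97$. The function $h=t/\cosh t$ solves $\Delta h=h$, and is therefore strictly increasing in $t$ on $P$. As $P$ is convex and symmetric, $\partial_{\mathbf n}h\ge0$ on $\partial P\cap\{t>0\}$, with strict inequality somewhere. So for nonzero $f$ vanishing on the mirror, integration over $P\cap\{t>0\}$ gives
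$$\int(|\nabla f|^2-f^2)=\int h^2|\nabla(f/h)|^2+\oint \frac{f^2}{h}\,\partial_{\mathbf n}h>0 .$$
Thus the odd part of $F$ vanishes, for every mirror. Hence $F$ is a Neumann eigenfunction on a fundamental tetrahedron for the symmetries of $P$.

In the Klein model centered at $o$, this tetrahedron is convex, of Euclidean diameter $\tanh R$. The hyperbolic energy is at least the Euclidean energy, and the volume density is at most $\cosh^4R$. The first nonzero Neumann eigenvalue of a convex Euclidean domain is at least $\pi^2/\operatorname{diam}^2$ \cite{PW}. So a nonconstant $F$ would have $\lambda\ge\pi^2/(\sinh^2R\cosh^2R)>1.18$.
\end{proof}

\subsection{Boundary Values}\label{sec:bv}
Use the ball model centered at $o$. Let $\sigma$ be normalized Lebesgue measure on $S^2$, let $\|\cdot\|_j$ be the Sobolev norms, and put $\cH=H^{-4}(S^2)$. For $s\in[1,2]$ and a character $\omega$, let $W$ act on distributions by
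$$(g\nu)(u)=\omega(g)\,\nu(|g'|^s\,u\circ g).$$
The Poisson transform $\cP_s\nu(y)=\nu\big((1-|y|^2)^s|y-\cdot\,|^{-2s}\big)$ satisfies $\cP_s(g\nu)=\omega(g)(\cP_s\nu)\circ g^{-1}$. It is a bijection from distributions onto the solutions of $\Delta F=s(2-s)F$ of at most exponential growth \cite{He,Le}. We use two standard complements.

First, if $F=\cP_s\nu$ is bounded, then $\nu\in\cH$. Indeed, $|y-\xi|^{-2s}$ is the Newtonian kernel $|y-\xi|^{-1}$ times a positive definite zonal kernel of mean at least $1/C$. So on the sphere $|y|=1-1/j$, the transform multiplies harmonics of degree $j$ by at least $j^{-3}/C$.

Second, if $s>1$ and $F$ is square-integrable on a half-space, then $\nu$ vanishes on its open ideal disc. This holds because $(1-|y|)^{s-2}F$ converges weakly to a nonzero multiple of $\nu$ as $|y|\to1$. Hence the boundary value of an $L^2$ eigenfunction on $\Gamma\backslash\HH^3$ is supported on the limit set.

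We next build a partition of unity adapted to the walls. For $m$ large, take a maximal $1$-separated set of points $y$ on the sphere of radius $m$ about $o$. Choose a smooth partition of unity on $S^2$, subordinate to the shadows from $o$ of the balls $B(y,3)$, whose members are at least $1/C$ on the shadows of the $B(y,1)$ and have $j$-th derivatives $O(e^{jm})$. The set of walls separating $o$ from $B(y,4)$ is closed under taking predecessors, so it is the set of walls separating $o$ from $wo$ for some $w\in W$. At most $C$ walls meet $B(y,4)$, so $\dist(y,wo)\le C$. Collecting terms with the same $w$, we obtain a set $\cW_m\subset W$ of \emph{blocks}, with
$$\#\cW_m\asymp e^{2m},\qquad |\dist(o,wo)-m|\le C,\qquad |w|\asymp m,$$
and functions $\psi_w\ge0$ of sum $1$, such that \emph{$\psi_w$ is compactly supported beyond each wall separating $o$ from $wo$.} Fix a reduced word for each block.

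Put $A_w\nu=\psi_w\cdot w\nu$. On $w^{-1}(\operatorname{supp}\psi_w)$, the map $w$ is a contraction by $e^{-m}$ with bounded distortion. The chain rule and the embedding $H^4\subset L^\infty$ give
\begin{equation}\label{eq:A}
\|A_w\|_{\cH\to\cH}\le Ce^{-m},\qquad \|A_w^*u\|_4\le Ce^{-4m}\|u\|_4+C_m\|u\|_3 .
\end{equation}
Let $Q_D$ be the projection onto harmonics of degree at most $D$. Iterating the second bound and dualizing, we get
\begin{equation}\label{eq:high}
\|(1-Q_D)A_{w_1}\cdots A_{w_j}\|\le(Ce^{-4m})^j+C_m^j/D .
\end{equation}

The next lemma says that invariance away from the circles $\partial D_v$ is already rigid, and remains so to first order in $s$. For $\omega=1$, let $\ell_g=\partial_s(g\sigma)|_{s=2}=-\log|(g^{-1})'|\,\sigma$. This is a cocycle for the action with $s=2$.

\begin{lemma}\label{lem:rigid}
Let $s\in[1,2]$, and let $\tau\in\R$, with $\tau=0$ unless $(s,\omega)=(2,1)$. Suppose that $\nu\in\cH$ satisfies $\nu=r_v\nu+\tau\ell_{r_v}$ on $D_v$ for every $v$. Then $\tau=0$. Moreover $\nu=0$, unless $(s,\omega)=(2,1)$, in which case $\nu$ is a multiple of $\sigma$.
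\end{lemma}

\begin{proof}
Iterating along a reduced word gives $\psi_w\nu=A_w\nu+\tau\psi_w\ell_w$. Suppose $u$ is supported in a disc of radius $\rho=e^{-m}$, and its $j$-th derivatives are at most $\rho^{-j}$ for $j\le4$. At most $C$ of the $\psi_w$ meet its support, so
\begin{equation}\label{eq:scale}
|\nu(u)|\ll\rho^s+|\tau|\rho^2\log(1/\rho).
\end{equation}
The defect $e_v=\nu-r_v\nu-\tau\ell_{r_v}$ obeys the same bound. It vanishes on $D_v$ and satisfies $r_ve_v=-e_v$, so it is supported on the circle $\partial D_v$. Covering this circle by $O(1/\rho)$ discs and letting $\rho\to0$, we find that $e_v=0$ if $s>1$.

If $s=1$, the same argument shows that $e_v$ kills every smooth function vanishing on the circle. So $e_v$ is a distribution on the circle, and $r_ve_v=\omega(r_v)e_v$. This gives $e_v=0$ when $\omega=1$. When $\omega=\det$, let $u$ be a face adjacent to $v$. Then $(1-r_u)e_v=(1-r_v)e_u$ is supported on two points, so it vanishes by \eqref{eq:scale}. The restriction of $\cP_1e_v$ to the wall $b_v^\perp$ is harmonic, and we have just shown that it is odd across each side of the pentagon $v$. It vanishes by the maximum principle, so again $e_v=0$.

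It follows that $F=\cP_s\nu+\tau\,\partial_s\cP_s\sigma$ satisfies $F\circ g=\omega(g)F$ and $\Delta F=s(2-s)F-2\tau$. If $(s,\omega)=(2,1)$, integration over $P$ gives $\tau=0$. Now apply Lemma \ref{lem:P}.
\end{proof}

\subsection{Small Subgroups}
Let $W$ act linearly on the right of $\R^{3,1}\oplus\R^V$ by $(y,c)\cdot r_v=(r_vy+c_vb_v,\,c)$. Then
\begin{equation}\label{eq:affine}
(y,c)\cdot g=\Big(g^{-1}\big(y-\textstyle\sum_vc_vH_v(g)\big),\,c\Big),
\end{equation}
where $H_v(g)$ is the sum of the $\beta_i$ over the steps of type $v$ in a word for $g$. These are the bending cocycles of \cite{JM}. Call a subgroup $K<W$ \emph{small} if its fixed space in $\R^{3,1}\oplus\R^V$ has codimension at most $3$.

\begin{lemma}\label{lem:small}
There is an absolute constant $\delta_0<1$ with the following property. A non-elementary small subgroup $K$ preserves a unique plane $\Pi$, and for all $y,y'\in\Pi$ and $t\ge0$,
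$$\#\{k\in K:\dist(y,ky')\le t\}\le Ce^{\delta_0t}.$$
\end{lemma}

\begin{proof}
The fixed space meets $\R^{3,1}$ nontrivially. Since $K$ is non-elementary, the intersection is a single spacelike line, whose orthogonal complement gives $\Pi$. By counting dimensions, the fixed space projects onto $\R^V$. So there are vectors $y_v$ with $H_v(k)=y_v-ky_v$ for all $k\in K$.

Regard $S^2$ as the set of null vectors $\xi$ with $\ip\xi o=-1$, and define
$$h_v(\xi)=\sum_\beta\max(\ip\beta\xi,0),$$
where $\beta$ runs over the unit normals, pointing away from $o$, of the walls of type $v$. The walls contributing at $\xi$ are nested, and one at distance $r$ from $o$ contributes at most $e^{-r}$. So $h_v$ is continuous.

Let $\xi$ be the attracting point of a loxodromic $k\in K$. A wall that separates $o$ from $k^jo$, but does not have $\xi$ beyond it, passes within bounded distance of $k^jo$. Since $k^{-j}\xi\to0$, such walls contribute $o(1)$ to $\ip{H_v(k^j)}\xi$. Therefore
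$$h_v(\xi)=\lim_j\ip{H_v(k^j)}\xi=\ip{y_v}\xi .$$
By continuity, each $h_v$ is linear on the limit set of $K$.

We claim that the convex hull of the limit set contains no disc of radius $C$. Otherwise, after conjugating by elements of $W$ and passing to a limit, we obtain a plane $\Pi$ meeting $P$ such that every $h_v$ is linear on all of $\partial\Pi$. This plane crosses $b_v^\perp$ for some $v$. The function $h_v$ is positive exactly on the union of the maximal open discs beyond walls of type $v$. These discs have disjoint closures, and $D_v$ is one of them. So $h_v$ vanishes at both ends of the arc $\partial\Pi\cap D_v$ and, by connectedness, at a third point of $\partial\Pi$. A linear function with three zeros on a circle vanishes on it. This is a contradiction, since $h_v>0$ on the arc.

By the claim, the limit set is uniformly porous in $\partial\Pi$, as seen from any point of its hull. It is thus covered by $Ce^{\delta_0t}$ arcs of length $e^{-t}$, for an absolute $\delta_0\in(0,1)$. So the unit neighborhood of the hull in $\Pi$ has area at most $Ce^{\delta_0t}$ within distance $t+1$ of that point. Nearest point projection is equivariant and $1$-Lipschitz, so we may assume that $y$ and $y'$ lie in the hull. The unit discs about the points $ky'$ overlap at most $C$ times, because $W$ is discrete and cocompact. The bound follows.
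\end{proof}

An elementary subgroup of $W$ is finite or preserves a geodesic. In either case, at most $C(1+t)$ of its elements carry a given point into a given ball of radius $t$.

\section{Proofs of Theorem \ref{thm:random} and Corollary \ref{cor:count}}\label{sec:proofs}

\subsection{The Random Manifold}\label{sec:model}
Let $\mathfrak p$ be a prime of $\Z[\varphi]$ of large prime norm $p$, and put $X=\mathcal L/\mathfrak p\mathcal L\cong\F_p^4$. The \emph{label of type $v$} of a point $x\in X$ is $\ip x{b_v}\in\F_p$. Labels of different types are always regarded as different. Set
$$\kappa=\lceil(\log\log p)^2\rceil,\qquad n=\kappa^3,\qquad d=2\lceil e^{\kappa^2}\rceil .$$
Then $(nd)^{Cn}=p^{o(1)}$. In particular, a nonzero element of $\Z[\varphi]$ whose two conjugates are at most $C^n$ in size remains nonzero modulo $\mathfrak p$. This applies to all the inner products and minors below.

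Fix a simple $d$-regular graph $\cG$ on $\lfloor p/d\rfloor$ vertices, with no odd cycle of length at most $16n$, and with nontrivial normalized eigenvalues at most $d^{-1/3}$ in absolute value. A Cayley graph of the cyclic group with $d/2$ random generators has these properties with high probability, by a union bound and Hoeffding's inequality. The construction has two stages, each performed independently for every type $v$.

\emph{First stage.} Distribute the labels of type $v$ uniformly at random among the vertices of $\cG$, in \emph{cells} of $d$ labels each, with fewer than $d$ left over. A \emph{step} of type $v$ from $x$ is a move
$$x\longmapsto x+(a'-a)b_v,\qquad a=\ip x{b_v},$$
where $a'$ lies in a cell adjacent to that of $a$. It changes the label of type $v$ from its \emph{source} $a$ to its \emph{target} $a'$. It does not change the labels of the faces adjacent to $v$, so steps of adjacent types can be commuted without altering their sources and targets. A \emph{path} is a sequence of steps. For a path from $x$ along a word for $g$, put $c_i=a_i+a_i'$. By induction, its endpoint and its sources are
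\begin{equation}\label{eq:path}
g^{-1}\Big(x-\sum_ic_i\beta_i\Big),\qquad a_j=\ip x{\beta_j}-\sum_{i<j}c_i\ip{\beta_i}{\beta_j}.
\end{equation}
Let $K_1(x)<K_2(x)<W$ be the groups generated by the words of the closed paths at $x$ of length at most $2n$ and $4n$, respectively. Call $x$ \emph{bad} if $K_2(x)$ is not small. We \emph{delete} the twelve labels of each bad point, and also the leftover labels.

\emph{Second stage.} At each vertex of $\cG$, choose a uniformly random bijection between the $d$ labels and the $d$ edges. Each edge of $\cG$ then pairs two labels. Retain each pair independently with probability $z$, and then discard the pairs containing a deleted label.

The remaining pairs define partial involutions $x\mapsto xr_v$ of $X$, which commute for adjacent faces. Put $\chi_g(x)=1$ if a reduced word for $g$ can be followed from $x$ using these involutions, and then write $xg$ for the endpoint. Otherwise put $\chi_g(x)=0$. Commutation and cancellation preserve the property that a word can be followed. Hence the choice of reduced word is irrelevant, and the union $\mathcal C_x$ of the tiles $gP$ with $\chi_g(x)=1$ is convex.

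The group $\Gamma_x=\{g:\chi_g(x)=1,\ xg=x\}$ acts cocompactly on $\mathcal C_x$, so it is convex cocompact. It is torsion-free. Indeed, a torsion element fixes a point in some tile $gP\subset\mathcal C_x$, and so gives a product of distinct commuting generators fixing $xg$. But such a product changes the corresponding labels. We define $M_{p,z}$ as the disjoint union of the manifolds $\Gamma_x\backslash\HH^3$, taking one $x$ from each orbit. The union of the $\Gamma_x\backslash\mathcal C_x$ is its \emph{core}, and consists of one tile for each point of $X$.

\subsection{Local Structure}
The three lemmas of this subsection hold with probability tending to $1$. The first two concern only the first stage.

\begin{lemma}\label{lem:bad}
At most $p^{1/10}$ labels are deleted.
\end{lemma}

\begin{proof}
At a bad point $x$ there are four closed paths, of length at most $4n$, whose words have a common fixed space of codimension at least $4$. Fix these words, and the pattern of equalities among all sources and targets; there are $p^{o(1)}$ choices. Form the graph whose vertices are the classes of equal labels and whose edges are the steps. It must be bipartite, as $\cG$ has no short odd cycles. Let $e$ be the number of edges in a spanning forest, and $t$ the number of types that occur.

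The choices of $x$ and of labels for the classes, for which the four paths are consistent and closed, form a vector space over $\F_p$. Impose the $e-t$ further conditions that, on the edges of the forest, $a+a'$ is a number $c_v$ depending only on the type. By bipartiteness, the same then holds on all edges. By \eqref{eq:affine} and \eqref{eq:path}, such a solution is determined by $(x,(c_v))\in\F_p^{4+t}$, which is fixed by the four words. These solutions therefore have dimension at most $t$, and the original space has dimension at most $e$.

Given distinct labels for the classes, the probability that every edge of the forest joins adjacent cells is at most $(2d^2/p)^e$. So the expected number of bad points is $p^{o(1)}$. Apply Markov's inequality.
\end{proof}

Call two labels of the same type \emph{close} if their cells are equal or adjacent.

\begin{lemma}\label{lem:stems}
The following holds for every $x\in X$ and every label $a$. Consider all paths from $x$ along reduced words of length at most $n$, and in them all steps whose source is close to $a$, or to a label of an earlier step. The stems of these steps lie in at most $n^C$ cosets $K_1(x)g$.
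\end{lemma}

\begin{proof}
After commuting and truncating, the step in question is the last one, and all other steps are its predecessors. Call such a path \emph{returning}. We first show that all labels of all these predecessors lie in one set $S$ of size at most $11n$.

Number the places in each cell. A path from $x$ is specified by a code, consisting of its word and, at each step, one of the $d^2$ places available for the target. Fix $x$, $a$ and six codes. Reveal the place of $a$, and follow the six codes in turn, revealing labels and places as needed. A step is \emph{known} if both its labels were revealed before its path began. A \emph{surprise} is either of the following events:
\begin{enumerate}
\item[(i)] an unrevealed source turns out to lie within distance $2$, in $\cG$, of a revealed label;
\item[(ii)] a step with an unknown predecessor has a source that is already revealed.
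\end{enumerate}
Condition on the preceding paths. Event (i) has probability $p^{-1+o(1)}$. Until the first surprise, the set of unknown steps is determined in advance, and each has its target in an unrevealed place. So their $c_i$ are independent and uniform, up to an error $O(n^2/p)$ in total variation.

Suppose step $j$ has an unknown predecessor. By \eqref{eq:pos} and \eqref{eq:path}, its source $a_j$ is a nonconstant affine function of these $c_i$. If $i<j$ is an unknown step of the same type, then $c_i$ has coefficients $-\ip{\beta_i}{\beta_j}$, $0$ and $1$ in $a_j$, $a_i$ and $a_i'$, respectively. So $a_j-a_i$ and $a_j-a_i'$ are nonconstant too. Thus a surprise has probability $p^{-1+o(1)}$.

A returning path whose last step has an unknown predecessor contains a surprise. So the probability that all six paths are of this kind is $p^{-6+o(1)}$. There are only $p^{5+o(1)}$ choices of $x$, $a$ and the codes, so with high probability this never happens. Choosing returning paths greedily, we may take $S$ to consist of $a$ and the labels of at most five of them.

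Now consider all paths, with any starting point, whose labels lie in $S$ and whose vectors $b_v$ span a given subspace $U\subset X$. We claim that the orthogonal projections to $U$ of their two endpoints take at most $n^C$ values. Use induction on $\dim U\le4$. Take the longest final segment of the path that spans a smaller space $U'$, and let $x'$ be its starting point. By induction, there are at most $n^C$ choices for the $U'$-projections of its ends, and these determine its displacement. The step before $x'$ has some type $v$ with $U=U'+\F_pb_v$, and $\ip{x'}{b_v}\in S$. These data determine the $U$-projection of $x'$, and hence that of the final point. The initial point is treated by reversing the path.

Consequently the paths from $x$ along our stems have at most $n^C$ endpoints. If stems $h$ and $h'$ lead to the same endpoint, then $h'h^{-1}\in K_1(x)$.
\end{proof}

\begin{lemma}\label{lem:mean}
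For all $g$ with $|g|\le n$, we have $\avg_x\chi_g(x)=z^{|g|}+O(p^{-1/4})$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bad}, deletion changes the average by $O(np^{-9/10})$, so we may ignore it. The two stages together then give uniformly random matchings of all but fewer than $d$ labels of each type. Follow a reduced word for $g$ along these matchings, from two independent uniform points. As in the last proof, \eqref{eq:pos} and \eqref{eq:path} show that the probability of meeting a repeated or leftover label is $p^{-1+o(1)}$. Otherwise all the pairs used are retained independently. So the average differs from $z^{|g|}$ by $p^{-1+o(1)}$ in mean square. Apply Chebyshev's inequality and sum over $g$.
\end{proof}

\subsection{The Transfer Operator}
Give $X$ the uniform probability measure. On $\ell^2(X)$, let $E$ be the projection onto constants, and put $(\rho_gf)(x)=\chi_g(x)f(xg)$. Call a block \emph{spanning} if the vectors $b_v$ of its letters span $\R^{3,1}$, and \emph{flat} otherwise. The flat blocks lie in finitely many subgroups of $W$, each finite or preserving a plane, so there are at most $Ce^m$ of them. On $\cH\otimes\ell^2(X)$, define
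$$L=\sum_{w\in\cW_m}A_w\otimes\rho_w,\qquad L_0=\sum_{w\text{ spanning}}z^{|w|}A_w,\qquad B=L-L_0\otimes E .$$

\begin{proposition}\label{prop:B}
For each $z\in(0,1)$ there is an $m$ such that, with probability tending to $1$, we have $\|B^\kappa\|\le2^{-\kappa}$ for all $s\in[1,2]$ and both $\omega$.
\end{proposition}

\begin{proof}
Fix a first stage satisfying Lemmas \ref{lem:bad} and \ref{lem:stems}. Expectations below refer to the second stage.

\smallskip\emph{Step 1: Centering.} A step with undeleted labels is retained with probability $z/d^2$. So, by the expansion of $\cG$ and Lemma \ref{lem:bad}, the operator $\mathbb E\rho_{r_v}$ is within $Cd^{-1/3}$ of $z$ times the average over translations by $\F_pb_v$. For a block $w$ with word $v_1\cdots v_l$, put
$$Y_w=\rho_w-\mathbb E\rho_{r_{v_1}}\cdots\mathbb E\rho_{r_{v_l}}\quad(w\text{ spanning}),\qquad Y_w=\rho_w\quad(w\text{ flat}).$$
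Averaging in a spanning set of directions gives $E$. So $B_1=\sum A_w\otimes Y_w$ satisfies $\|B^\kappa-B_1^\kappa\|\le C_m^\kappa d^{-1/3}$. Take $D=p^{1/3}$. By \eqref{eq:high}, for $m$ large, $\|(1-Q_D)B_1^\kappa\|\le8^{-\kappa}$. The operator $T=Q_DB_1^\kappa$ is $C_m^\kappa$-Lipschitz in $s$. Using a net of spacing $1/p$, it suffices to prove that, for fixed $s$ and $\omega$,
\begin{equation}\label{eq:goal}
\mathbb P(\|T\|>4^{-\kappa})\le p^{-2}.
\end{equation}

\smallskip\emph{Step 2: The trace.} If $A_{w_1}\cdots A_{w_\kappa}\ne0$, there is a $\xi\in S^2$ such that the gallery $w_1\cdots w_\kappa$ crosses each of its walls towards $\xi$. The concatenated word is then reduced. Let $q=\lceil\log p\rceil$, and expand $\operatorname{tr}(TT^*)^q$. We obtain a sum over closed paths with undeleted labels, made up of $2q$ \emph{legs}. Each leg is a reduced word consisting of $\kappa$ blocks or inverses of blocks. By \eqref{eq:A}, the trace over $\cH$ contributes at most $p(Ce^{-m})^{2q\kappa}$ to each term.

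Each step uses two cells. Whether it is retained depends only on the bijections at these cells and on the edge between them. Call a step \emph{forward stale} if it shares a cell with an earlier step of the closed path, and \emph{backward stale} if it shares a cell with a later one. If some spanning block has no stale step of either kind, its centered factor has mean zero and is independent of the rest. We discard these paths.

In the remaining terms we replace each difference by a sum and expand, at the cost of a factor $2^{2q\kappa}$. In each resulting term, the \emph{weight} of a path is the probability that all its steps are retained, where the steps of certain prescribed blocks each use an independent copy of the second stage. The weight is a product of successive conditional probabilities, which may be taken in forward or in backward order. In either order, given the past and the type of the next step,
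\begin{equation}\label{eq:damp}
\begin{gathered}
\text{the conditional probabilities sum to at most $1$ over all targets,}\\
\text{and to at most $z$ over the targets for which the step is not stale.}
\end{gathered}
\end{equation}

\smallskip\emph{Step 3: The profile of a leg.} Consider a leg $g=w_1\cdots w_\kappa$ from $x$ to $x'$, drawn in $\HH^3$ as a gallery starting at $o$. Neither $x$ nor $x'$ is bad. Among the forward stale steps of the leg, choose one whose stem $h$ is longest; put $h=1$ if there are none. The wall of any forward stale step after position $|h|$ passes near the gallery at some position at most $|h|$, namely the length of its stem. By convexity, it passes within distance $C$ of position $|h|$. So there are at most $C$ such steps.

Call a block \emph{forward old} if it lies within the first $|h|$ steps, and define \emph{backward old} symmetrically, starting from $x'$. Apart from at most $C$ exceptional blocks, a block that is not forward old has no forward stale step, and likewise backwards. By Step 2, a non-exceptional block that is old in neither direction is flat.

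By Lemma \ref{lem:stems}, once the preceding legs are given,
\begin{equation}\label{eq:cosets}
\text{$h$ lies in one of at most $qn^C=e^{o(\kappa)}$ known cosets of $K_1(x)$.}
\end{equation}
The product of the $i$ forward old blocks is within distance $C_m$ of $h$. So, given $h$, there are at most $C_mC^i$ choices for these blocks.

The groups $K_2(x)$ and $gK_2(x')g^{-1}$ are small, and each contains both $K_1(x)$ and $gK_1(x')g^{-1}$. Suppose one of the last two groups is non-elementary. Then by Lemma \ref{lem:small}, all four preserve a common plane $\Pi$. Its position relative to either end of the leg is determined by the point of $X$ at that end. Call the leg \emph{planar} if this happens and the geodesic $[o,go]$ comes within distance $1$ of $\Pi$. A planar leg has indices $\alpha\le\alpha'$ such that, to within distance $C$:
\begin{itemize}
\item the blocks before $\alpha$ follow the perpendicular from $o$ to $\Pi$;
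\item the blocks strictly between $\alpha$ and $\alpha'$ follow $\Pi$;
\item the blocks after $\alpha'$ follow the perpendicular from $\Pi$ to $go$.
\end{itemize}
We count the blocks $\alpha$ and $\alpha'$ as exceptional.

The \emph{profile} of a leg records which blocks are forward old, backward old and exceptional, whether the leg is planar, and $\alpha,\alpha'$. There are at most $\kappa^C$ profiles.

\smallskip\emph{Step 4: Counting in both directions.} Put
$$\theta=\max\big(z^{m/C},\,e^{-(1-\delta_0)m}\big).$$
By \eqref{eq:damp}, a block with no forward stale step gains a factor $\theta$ in the forward order. Fix the preceding legs and the profile of the next one. We claim that the total conditional weight of the possible legs is at most $e^{o(\kappa)}\prod_jF_j^+$, the product being over the non-exceptional blocks, where $F_j^+$ is given by the following table.
$$
\begin{array}{c|c|c}
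F_j^+&\text{non-planar leg}&\text{planar leg}\\ \hline
C&\text{forward old}&j<\alpha\\
Ce^{m}\theta&\text{old in neither direction}&\alpha<j<\alpha'\\
Ce^{2m}\theta&\text{backward old only}&j>\alpha'
\end{array}
$$
The exceptional blocks cost only $C_m$ in total.

Suppose the leg is not planar. If $K_1(x)$ is elementary, each coset in \eqref{eq:cosets} contains at most $C_m\kappa$ candidates for $h$. If not, then $[o,go]$ stays at distance more than $1$ from $\Pi$, so its projection to $\Pi$ has diameter at most $C$. By Lemma \ref{lem:small}, each coset then contains at most $C$ candidates. This gives the first row. The second row counts flat blocks, and the third counts all blocks, both with the gain $\theta$.

Suppose the leg is planar, and that $l$ of its forward old blocks lie strictly between $\alpha$ and $\alpha'$. The projections of $o$ and $ho$ to $\Pi$ are at distance at most $l(m+C)+C_m$. By \eqref{eq:cosets} and Lemma \ref{lem:small}, the forward old blocks thus cost $Ce^{\delta_0m}\le Ce^m\theta$ each in the middle range, and $C$ each outside it, up to a total factor $e^{o(\kappa)}$. Any other block gains $\theta$. Since $\Pi$ is known, it has at most $C$, $Ce^m$ or $Ce^{2m}$ possibilities in the three ranges. This proves the claim.

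In backward order we get the same bound with factors $F_j^-$, obtained by exchanging the two directions. In every case
$$F_j^+F_j^-\le Ce^{2m}\theta .$$
Now fix the profiles of all $2q$ legs, and sum over the $p^4$ starting points. The total weight is at most both the forward and the backward bound, and hence at most their geometric mean, which is at most $p^4(Ce^m\theta^{1/2})^{2q\kappa}$ for $p$ large. Summing over profiles, and restoring the factors from Step 2, we get
$$\mathbb E\|T\|^{2q}\le p^5(C\theta^{1/2})^{2q\kappa}.$$
Here $C$ is absolute, while $\theta\to0$ as $m\to\infty$ because $z<1$. Choose $m$ with $C\theta^{1/2}\le1/8$. Then \eqref{eq:goal} follows from Markov's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:random}}
Call an outcome \emph{good} if it satisfies Lemma \ref{lem:mean} and Proposition \ref{prop:B}. The eigenfunctions on the orientation cover split according to the character $\omega$. A real $L^2$ eigenfunction with character $\omega$ and parameter $s\in(1,2]$ lifts to bounded functions $F_x$ on $\HH^3$, with $F_x=\omega(g)F_{xg}\circ g^{-1}$ whenever $\chi_g(x)=1$. Write $F_x=\cP_s\mu_x$, with $\mu_x\in\cH$, and put $\mu=(\mu_x)$ and $\bar\mu=\avg_x\mu_x$.

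If $\chi_w(x)=1$, then $\mu_x=w\mu_{xw}$. If $\chi_w(x)=0$, then $\psi_w$ is supported beyond a wall that bounds $\mathcal C_x$, hence off the limit set, and so $\psi_w\mu_x=0$. Therefore $\mu=L\mu$. For a good outcome this gives
\begin{equation}\label{eq:mu}
\mu=(1-B)^{-1}(L_0\bar\mu\otimes1),\qquad\|(1-B)^{-1}\|\le C_m^\kappa .
\end{equation}
In particular $\bar\mu\ne0$.

\smallskip\emph{The averaged equation.} We claim that, for $p$ large and all $u\in C_c^\infty(D_v)$,
\begin{equation}\label{eq:avg}
|(\bar\mu-z\,r_v\bar\mu)(u)|\le2^{-\kappa^2/2}\,\|\bar\mu\|\,\|u\|_4 .
\end{equation}
On $D_v$ we have $\mu_x=\chi_{r_v}(x)\,r_v\mu_{xr_v}$. So the left side of \eqref{eq:avg} equals $|\avg_x(\chi_{r_v}(x)-z)\mu_x(r_v^*u)|$, where $r_v^*u$ is supported off $\overline{D_v}$.

Truncate the Neumann series in \eqref{eq:mu} after $\kappa^2$ terms. The error is at most $C_m^\kappa2^{-\kappa^2}\|\bar\mu\|$. What remains is a sum of at most $C_m^{\kappa^2}$ terms of the form
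$$c\,A_{w_1}\cdots A_{w_j}L_0\bar\mu\otimes\chi_g,\qquad |c|\le1,\quad g=w_1\cdots w_i,\quad 0\le i\le j<\kappa^2 .$$
Such a term vanishes on $r_v^*u$ if $g$ crosses the wall $b_v^\perp$. Otherwise $|r_vg|=|g|+1$, and Lemma \ref{lem:mean} gives
$$\avg_x(\chi_{r_v}-z)\chi_g=\avg_x\chi_{r_vg}-z\avg_x\chi_g=O(p^{-1/4}).$$
This proves \eqref{eq:avg}.

Consider any sequence of such $\bar\mu$, normalized to have norm $1$, for which \eqref{eq:avg} holds and $p\to\infty$. For each fixed $m'$, iterating \eqref{eq:avg} gives
\begin{equation}\label{eq:fixed}
\bar\mu=\sum_{w\in\cW_{m'}}z^{|w|}A_w\bar\mu+o(1).
\end{equation}
By \eqref{eq:high}, we get $\|(1-Q_D)\bar\mu\|\le Ce^{-2m'}+C_{m'}/D+o(1)$. Hence the sequence is precompact in $\cH$.

\smallskip\emph{Uniqueness.} We show that for $z$ close to $1$, and $p$ large in terms of $z$, a good outcome has no eigenvalue below $1$ with $\omega=\det$, and at most one with $\omega=1$. If not, there is a sequence of counterexamples with $z\to1$, in which $p$ grows as fast as we please in terms of $m=m(z)$. By precompactness, \eqref{eq:avg} and Lemma \ref{lem:rigid}, any eigenfunctions along this sequence eventually have $\omega=1$, and they have $s\to2$. After scaling so that $\bar\mu(1)=1$, they also have $\bar\mu\to\sigma$.

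So we must have pairs of orthogonal eigenfunctions $F,F'$ of this kind. Put
$$\eta=\|\bar\mu-\bar\mu'\|+|s-s'|.$$
Suppose $\eta\ge2^{-\kappa^2/4}$ along a subsequence. Subtract the two instances of \eqref{eq:avg} and divide by $\eta$. With $\nu=(\bar\mu-\bar\mu')/\eta$ and $\tau=(s-s')/\eta$, we obtain
$$\nu=r_v\nu+\tau\ell_{r_v}+o(1)\quad\text{on }D_v ,$$
for the action with $s=2$. The extra term is smooth, so the argument following \eqref{eq:fixed} again gives precompactness. A limit satisfies the hypothesis of Lemma \ref{lem:rigid}, with $\nu(1)=0$ and $\|\nu\|+|\tau|=1$. This contradicts that lemma.

Hence eventually $\eta<2^{-\kappa^2/4}$. By \eqref{eq:mu} and the resolvent identity,
$$\|\mu-\mu'\|+|s-s'|\,\|\mu\|\le C_m^\kappa\eta\to0 .$$
So the integral of $(F-F')^2$ over the core is $o(p^4)$. On the other hand $\avg_xF_x\to1$ on $P$, so by orthogonality $\|F-F'\|^2\ge\|F\|^2\ge p^4/C$.

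To see that this is impossible, let $r$ be the distance to the core. By convexity, the field $\tanh r\,\nabla r$ has divergence at least $\cosh^{-2}r+2\tanh^2r\ge1$ outside the core. Integration by parts gives $\int_{r>0}f^2\le4\int|\nabla f|^2$ for all $f\in H^1$. The eigenvalues of $F$ and $F'$ tend to $0$, so almost all of the mass of $F-F'$ lies in the core. This contradiction proves uniqueness.

\smallskip\emph{Existence and dimension.} By Lemma \ref{lem:mean}, the core has at most $C(1-z)p^4$ unglued faces. So the test function $\max(0,1-r)$ has Rayleigh quotient at most $C(1-z)$. For $z$ close to $1$, there is thus exactly one eigenvalue $s(2-s)$ below $1$, and it is at most $1/2$. Its eigenfunction is nonnegative, so $\bar\mu$ is a positive measure.

Fix such a $z$, and let $p\to\infty$ along any sequence of good outcomes. After normalizing and passing to a subsequence, $s$ converges, and $\bar\mu$ tends to a nonzero positive measure $\nu$ with $\nu=z\,r_v\nu$ on each $D_v$. The support of $\nu$ is $W$-invariant, so it is all of $S^2$. As $\psi_w\circ w\ge1/C$ on a disc of radius $1/C$, we have $(A_w\nu)(1)\asymp e^{-sm'}$, uniformly in $m'$ and $w\in\cW_{m'}$. By \eqref{eq:fixed}, the limiting value of $s$ is
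$$\delta(z):=\lim_{m'\to\infty}\frac1{m'}\log\sum_{w\in\cW_{m'}}z^{|w|},$$
which does not depend on the subsequence. Since $|w|\asymp m'$ and $\#\cW_{m'}\asymp e^{2m'}$, the function $\delta(z)$ is continuous, is less than $2$, and tends to $2$ as $z\to1$. \qed

\subsection{Proof of Corollary \ref{cor:count}}
In infinite volume we always have $\lambda_0>0$ and $\lambda_1\le1$, so the first assertion is immediate from Theorem \ref{thm:main}. For the second, expand the automorphic kernel of $f(\dist(\cdot,\cdot)-R)$ spectrally at $(o,o)$. At the spectral value $1+t^2$, its spherical transform is
$$4\pi\int_0^\infty f(r-R)\,\frac{\sin tr}{t}\,\sinh r\,dr .$$
For real $t$ this is $O(Re^R(1+|t|)^{-5})$, and the local spectral measure of $\{|t|\le T\}$ is $O(1+T^3)$. So the continuous spectrum contributes $O(Re^R)$. The only other point of the spectrum is $t=i(\delta-1)$, which gives the main term up to an error $O(e^R)$. \qed

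\end{document}
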